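\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[colorlinks, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Non-existence of entropy solutions for the multidimensional pressureless Euler equations}
\author{Claude}
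\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An entropy solution of the pressureless Euler equations is a weak solution that locally dissipates every convex function of the velocity. We show that in every dimension $d \geq 6$ global entropy solutions need not exist, even for a smooth initial velocity and a smooth mass distribution on a three-dimensional submanifold. The proof uses a superposition principle to represent entropy solutions by stochastic processes that coincide with their own Markovian projections. As an application, we show that no sequence of sticky particle approximations of these data converges to a global weak solution.
\end{abstract}

\section{Introduction}
The pressureless Euler equations describe a cloud of particles that move freely except when they collide. They go back to Zel'dovich's model of structure formation in the universe \cite{Zel}. In terms of a mass distribution $\rho$ and a velocity field $v$ on $\R^d$, they read
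\begin{equation}\label{euler}
	\partial_t \rho + \dv(\rho v) = 0, \qquad
	\partial_t(\rho v) + \dv(\rho v \otimes v) = 0.
\end{equation}
An inelastic collision replaces velocities by averages. Jensen's inequality therefore leads to the admissibility condition of Bouchut \cite{Bou}:
\begin{equation}\label{entropy}
	\partial_t\bigl(\rho S(v)\bigr) + \dv\bigl(\rho v S(v)\bigr) \leq 0
	\quad\text{for every convex } S: \R^d \to \R.
\end{equation}
We call a weak solution of \eqref{euler} that satisfies \eqref{entropy} an entropy solution. The problem is to decide whether every initial datum, say with compactly supported mass and bounded velocity, has a global entropy solution.

Several other notions of solution are in use, and the differences matter here. A \emph{sticky} solution requires particles that meet to stay together. Condition \eqref{entropy} is much more permissive: particles may merge, lose only part of their relative velocity, or pass through each other. At the other end, one may ask only for the energy inequality, which corresponds to the single function $S(v) = |v|^2$.

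In dimension one, global solutions were constructed from sticky particle dynamics by E, Rykov and Sinai \cite{ERS} and by Brenier and Grenier \cite{BG}. Dermoune \cite{Der99} described them by conditional expectations, and uniqueness under Oleinik's condition is treated in \cite{HW, HK}. In higher dimensions, Sever \cite{Sev} proposed a general existence theorem; see also \cite{Der05} and Section~\ref{Ex2}. Bressan and Nguyen \cite{BN} identified an error in Sever's argument and constructed countably many point masses in the plane that admit no sticky solution. This does not decide the problem for entropy solutions, since the free motion of countably many point masses is always one. Cavalletti, Sedjro and Westdickenberg \cite{CSW} obtained measure-valued solutions in every dimension, and Carrillo, Feireisl, Gwiazda and \'Swierczewska-Gwiazda \cite{CFGS} obtained weak solutions by convex integration. The closest work to ours is that of Bianchini and Daneri \cite{BD}. They introduced a compact class of dissipative solutions and proved that, for a comeager set of data, its only member is a free flow without collisions. For general data, the existence of entropy solutions has remained open; see \cite{AL} for a recent discussion of the multidimensional theory.

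We answer the question negatively in every dimension $d \geq 6$. In our example the initial velocity is of class $C_c^\infty$, and the initial mass has a smooth density on a three-dimensional submanifold. No two particles meet up to and including time $1$, and no entropy solution exists beyond that time. Our argument does not cover the dimensions $2 \leq d \leq 5$.

Our framing of the link between solutions and processes follows the theory of Markovian projections \cite{Gyo, BS}, in the form given by Larsson and Long \cite{LL}. They condition the characteristics of a process on its current state to obtain a forward equation, and they return from the equation to a process by a superposition principle. We set up both passages for \eqref{euler}--\eqref{entropy}. An entropy solution then becomes a process whose velocity is a reverse martingale and which equals its own Markovian projection. Such a process obeys a symmetry constraint on its conditional covariances, and we design the data so that this constraint is incompatible with a continuation past time $1$. Two further ideas are borrowed. Letting collision times accumulate from the right is the device of \cite{BN}, and constraining a probability measure through commutation relations is familiar from Tartar's compensated compactness \cite{Tar}.

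Section~\ref{sec2} contains the definitions and three lemmas. The superposition principle (Theorem~\ref{thm_sp}) and the counterexample (Theorem~\ref{thm_ne}) are proved in Section~\ref{sec3}. Section~\ref{sec4} gives three applications.

The time horizon $T$ is always finite, and our notation is as follows:
\begin{itemize}[nosep]
\item $\mathcal{P}(\R^n)$ denotes the Borel probability measures on $\R^n$, and $\mu(H) = \int H \,d\mu$.
\item $\mathbb{S}_+^d$ denotes the cone of symmetric positive semi-definite $d \times d$ matrices.
\item For random vectors $A$ and $B$, $\Cov(A, B)$ is the matrix with entries $\Cov(A_i, B_j)$.
\item $|E|$ is the Lebesgue measure of a set $E \subseteq \R^n$.
\end{itemize}

\section{Prerequisites and Preliminary Results}\label{sec2}
We first describe solutions in terms of measures, then in terms of processes. The last subsection contains the lemmas behind the counterexample.

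\subsection{Entropy Solutions}
It is convenient to work with the joint law of position and velocity. We say that $f \in \mathcal{P}(\R^d \times \R^d)$ is \emph{monokinetic} if it is concentrated on the graph of a Borel map $\R^d \to \R^d$. We identify a pair $(\rho, v)$ with the image of $\rho$ under $x \mapsto (x, v(x))$.

\begin{definition}[Entropy solution]\label{def_ent}
Let $f_0 \in \mathcal{P}(\R^{2d})$ have compact support. A \emph{measure-valued entropy solution} on $[0, T)$ with initial law $f_0$ is a Borel family $(f_t)_{0 < t < T}$ in $\mathcal{P}(\R^{2d})$ such that $\int_0^T f_t(|v|^2) \,dt < \infty$ and
\begin{equation}\label{ent_weak}
	\int_0^T \!\! \int S(v) \bigl(\partial_t \varphi + v \cdot \nabla \varphi\bigr) \,df_t \,dt
	+ \int S(v) \varphi(0, x) \,df_0 \geq 0
\end{equation}
for all convex Lipschitz $S: \R^d \to \R$ and all nonnegative $\varphi \in C_c^1([0, T) \times \R^d)$. It is an \emph{entropy solution} if, in addition, $f_t$ is monokinetic for $t = 0$ and for a.e.\ $t \in (0, T)$.
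\end{definition}

In the monokinetic case, \eqref{ent_weak} is the weak form of \eqref{entropy} with the initial datum included. The choices $S = \pm 1$ and $S = \pm v_i$ give \eqref{euler}.

The \emph{free flow}, in which $f_t$ is the law of $(x + tv, v)$ under $f_0$, satisfies \eqref{ent_weak} with equality. So measure-valued entropy solutions always exist, and the difficulty is to find a monokinetic one.

\subsection{Dissipative Flows and Their Projections}
The following is a probabilistic formulation of the dissipative solutions of \cite{BD}, with a general backward filtration.

\begin{definition}[Dissipative flow]
Let $(\G_t)_{0 \leq t < T}$ be a decreasing family of $\sigma$-algebras, each containing the null sets, on a complete probability space. A \emph{dissipative flow} is a pair $(X, V)$ of bounded measurable $\R^d$-valued processes such that for every $t \in [0, T)$:
\begin{enumerate}[label=(\roman*), nosep]
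\item $X_t = X_0 + \int_0^t V_r \,dr$, and $X_t$ is $\G_t$-measurable,
\item $V_t = \E[V_0 \,|\, \G_t]$.
\end{enumerate}
\end{definition}

Put $e(t) = \E|V_t|^2$. Since $V$ is a reverse martingale, $\E|V_r - V_t|^2 = e(r) - e(t)$ for $r \leq t$. For points $0 = t_0 < \dots < t_n < T$ with mesh $\delta$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{mesh}
	\sum_{i=0}^{n-1} (t_{i+1} - t_i) \sqrt{e(t_i) - e(t_{i+1})} \leq \sqrt{\delta T e(0)}.
\end{equation}

By \cite{BS}, Proposition 5.1, if $\alpha$ is a bounded measurable process with values in a closed convex set $C \subseteq \R^n$, then $\E[\alpha_t \,|\, X_t] = a(t, X_t)$ for a.e.\ $t$, for some jointly measurable $C$-valued function $a$. Hence there are measurable functions $b$ and $a$, with values in $\R^d$ and $\mathbb{S}_+^d$, such that for a.e.\ $t$,
\begin{equation*}
	b(t, X_t) = \E[V_t \,|\, X_t], \qquad a(t, X_t) = \Cov(V_t, V_t \,|\, X_t).
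\end{equation*}
The function $b$ is the drift of the Markovian projection of $X$.

\begin{proposition}\label{prop_proj}
Let $(X, V)$ be a dissipative flow. The laws $f_t$ of $(X_t, V_t)$ form a measure-valued entropy solution, and the laws $\rho_t$ of $X_t$ satisfy
\begin{equation}\label{reynolds}
	\partial_t \rho + \dv(\rho b) = 0, \qquad
	\partial_t(\rho b) + \dv(\rho b \otimes b + \rho a) = 0
\end{equation}
in the sense of distributions. Moreover, $f_t$ is monokinetic for a.e.\ $t$ if and only if $a = 0$ almost everywhere with respect to $\rho_t(dx) \,dt$.
\end{proposition}

\begin{proof}
Let $S$, $\varphi$ be as in Definition~\ref{def_ent}. Take $0 = t_0 < \dots < t_n < T$ such that $\varphi(t, \cdot) = 0$ for $t \geq t_n$. Since $X_{t_{i+1}}$ is $\G_{t_{i+1}}$-measurable, Jensen's inequality gives
\begin{equation*}
	\E[\varphi(t_{i+1}, X_{t_{i+1}}) S(V_{t_{i+1}})] \leq \E[\varphi(t_{i+1}, X_{t_{i+1}}) S(V_{t_i})].
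\end{equation*}
Subtracting $\E[\varphi(t_i, X_{t_i}) S(V_{t_i})]$ and summing over $i$, we find
\begin{equation*}
	-\E[\varphi(0, X_0) S(V_0)]
	\leq \sum_{i=0}^{n-1} \int_{t_i}^{t_{i+1}} \E\bigl[S(V_{t_i}) (\partial_t \varphi + V_t \cdot \nabla \varphi)(t, X_t)\bigr] \,dt.
\end{equation*}
By \eqref{mesh}, the error made by replacing $S(V_{t_i})$ with $S(V_t)$ vanishes with the mesh. This proves \eqref{ent_weak}. Taking $S = \pm 1$, $S = \pm v_i$ and conditioning on $X_t$ yields \eqref{reynolds}. Finally, $f_t$ is monokinetic exactly when $V_t = \E[V_t \,|\, X_t]$ a.s.
\end{proof}

\subsection{Key Lemmas}
The first lemma compares a dissipative flow with the free motion $X_0 + tV_0$. The symmetry that it asserts expresses conservation of angular momentum.

\begin{lemma}\label{lem_cov}
Let $(X, V)$ be a dissipative flow. For every $t \in [0, T)$, almost surely,
\begin{equation*}
	\E[X_0 + tV_0 \,|\, \G_t] = X_t
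	\quad\text{and}\quad
	\Cov(X_0 + tV_0, V_0 \,|\, \G_t) \in \mathbb{S}_+^d.
\end{equation*}
\end{lemma}

\begin{proof}
We have $X_0 + tV_0 - X_t = \int_0^t (V_0 - V_r) \,dr$ and $\E[V_0 - V_r \,|\, \G_r] = 0$. Since $\G_t \subseteq \G_r$ for $r \leq t$, the first claim follows. As $V_r - V_t$ is $\G_r$-measurable, the conditional covariance equals
\begin{equation*}
	\E\biggl[\int_0^t (V_0 - V_r) \otimes (V_0 - V_t) \,dr \,\bigg|\, \G_t\biggr]
	= \E\biggl[\int_0^t (V_0 - V_r) \otimes (V_0 - V_r) \,dr \,\bigg|\, \G_t\biggr]. \qedhere
\end{equation*}
\end{proof}

Next we introduce a family of straight trajectories in $\R^6$ for which this symmetry is very restrictive. Given $(s, \xi) \in \R \times \R^3$ and a time $u \in \R$, put
\begin{equation}\label{def_Z}
\begin{gathered}
	x = \xi_1 + us, \qquad y = \xi_2 + us^2, \qquad z = \xi_3 + us^3,\\
	Z(u) \coloneqq \bigl(x,\ y,\ z,\ uy - x^2,\ uz - xy,\ xz - y^2\bigr).
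\end{gathered}
\end{equation}
The terms in $u^2$ cancel, so $Z$ is affine in $u$, with velocity
\begin{equation}\label{def_Zp}
	Z' = \bigl(s,\ s^2,\ s^3,\ \xi_2 - 2s\xi_1,\ \xi_3 - s\xi_2 - s^2\xi_1,\ s\xi_3 - 2s^2\xi_2 + s^3\xi_1\bigr).
\end{equation}
For $(u, w) \in \R \times \R^6$ define
\begin{equation*}
	D_1 \coloneqq uw_2 - w_1^2 - w_4, \qquad
	D_2 \coloneqq uw_3 - w_1w_2 - w_5, \qquad
	D_3 \coloneqq w_1w_3 - w_2^2 - w_6.
\end{equation*}
All the lines $(u, Z(u))$ lie in the four-dimensional manifold $\mathcal{M} \coloneqq \{D_1 = D_2 = D_3 = 0\}$.

\begin{lemma}\label{lem_rigid}
Let $(s, \xi)$ be a bounded random vector, and let $m(u) \coloneqq \E Z(u)$. Suppose that $\Cov(Z(u), Z')$ is symmetric for one, and hence for every, $u \in \R$. Then:
\begin{enumerate}[label=(\roman*), nosep]
\item $D_1(u, m(u)) = \Var(Z_1(u))$ for all $u$.
\item If $s$ is a.s.\ constant, then so is $Z'$.
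\item If $s$ is not a.s.\ constant and takes values in an interval of length $\delta$, there are $\sigma, \gamma \in \R$ with $0 < \sigma^2 - 4\gamma \leq 4\delta^2$ such that for all $u$,
\begin{equation*}
	D_2(u, m(u)) = \sigma D_1(u, m(u)), \qquad D_3(u, m(u)) = \gamma D_1(u, m(u)).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the identity $u\E y - (\E x)^2 - \E[uy - x^2] = \Var(x)$.

For (ii), the components $Z_1', Z_2', Z_3'$ are constant. By symmetry, $\Cov(\xi_i, Z_j') = \Cov(Z_j(0), Z_i') = 0$ for $i \leq 3$ and all $j$. By \eqref{def_Zp}, each $Z_j'$ is an affine function of $\xi$ with constant coefficients. Hence $\Var(Z_j') = 0$.

For (iii), set
\begin{equation*}
	\sigma \coloneqq \frac{\Cov(s, s^2)}{\Var(s)}, \qquad
	\gamma \coloneqq \sigma \E s - \E[s^2], \qquad
	\alpha \coloneqq s^2 - \sigma s + \gamma,
\end{equation*}
so that $\E\alpha = \E[s\alpha] = 0$. If $\tilde{s}$ is an independent copy of $s$, then
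\begin{equation*}
	\sigma = \frac{\E[(s + \tilde{s})(s - \tilde{s})^2]}{\E[(s - \tilde{s})^2]}.
\end{equation*}
Thus $\sigma/2$ lies in the given interval, and $\sigma^2 - 4\gamma = 4\E[(s - \sigma/2)^2] \in (0, 4\delta^2]$.

Let $\mathcal{A}$ be the space of linear combinations of $1, u, Z_1(u), \dots, Z_6(u)$ with constant deterministic coefficients. For functions $F$, $G$ of $u$, write $[F, G] \coloneqq FG' - GF'$. The difference between $\E([F, G])$ and $[\E F, \E G]$ is $\Cov(F, G') - \Cov(G, F')$. The symmetry assumption therefore gives
\begin{equation}\label{commute}
	\E\bigl([F, G]\bigr) = [\E F, \E G], \qquad F, G \in \mathcal{A}.
\end{equation}
Define
\begin{equation*}
	p \coloneqq y - \sigma x + \gamma u - p_0, \qquad q \coloneqq z - \sigma y + \gamma x - q_0.
\end{equation*}
Since $p' = \alpha$ and $q' = s\alpha$ have mean zero, we can choose the constants $p_0$, $q_0$ so that $\E p = \E q = 0$ for all $u$. By \eqref{commute}, every bracket of $p$ or $q$ with an element of $\mathcal{A}$ then has mean zero. The following functions also belong to $\mathcal{A}$:
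\begin{equation}\label{hkl}
\begin{split}
	h &\coloneqq uy - x^2 = Z_4,\\
	k &\coloneqq uq - xp = Z_5 - \sigma Z_4 - q_0 u + p_0 x,\\
	l &\coloneqq xq - yp = Z_6 - \gamma Z_4 - q_0 x + p_0 y.
\end{split}
\end{equation}
With $\chi \coloneqq q - sp$, their derivatives are
\begin{equation*}
	h' = (y - xs) - s(x - us), \qquad k' = \chi - \alpha(x - us), \qquad l' = s\chi - \alpha(y - xs).
\end{equation*}
Substituting these and expanding, we obtain five identities:
\begin{align}
	[q, k] - [p, l] &= \chi^2, \label{id1}\\
	k' + [x, p] - [u, q] &= 2\chi, \label{id2}\\
	l' + [y, p] - [x, q] &= 2s\chi, \label{id3}\\
	[x, k] - [u, l] - [h, p] &= 2(x - us)\chi, \label{id4}\\
	[y, k] - [x, l] - [h, q] &= 2(y - xs)\chi. \label{id5}
\end{align}
Now take expectations. From \eqref{id1} we get $\E[\chi^2] = 0$, so all the right-hand sides vanish a.s. By \eqref{id2} and \eqref{id3}, the means $\E k$ and $\E l$ do not depend on $u$. Then \eqref{id4}, \eqref{id5} and \eqref{commute} give
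\begin{equation*}
	\E l - \E s \,\E k = 0, \qquad \E s \,\E l - \E[s^2] \,\E k = 0.
\end{equation*}
Since $\Var(s) > 0$, it follows that $\E k = \E l = 0$. Finally, \eqref{hkl} shows that at the point $(u, m(u))$,
\begin{equation*}
	D_2 - \sigma D_1 = u \,\E q - \E x \,\E p - \E k = 0, \qquad
	D_3 - \gamma D_1 = \E x \,\E q - \E y \,\E p - \E l = 0. \qedhere
\end{equation*}
\end{proof}

The third lemma selects a subfamily of the lines \eqref{def_Z} by setting $\xi_1 = -g(s)$. These lines are disjoint for $u \leq 0$, but a fixed proportion of them overlap at arbitrarily small positive times.

\begin{lemma}\label{lem_overlap}
There exist a nondecreasing $g \in C^\infty(\R)$, strictly increasing on $[0, 1]$, and positive numbers $u_n \to 0$ with the following property. Let $Q \coloneqq [0, 1]^3$ and
\begin{equation*}
	\Phi_u(s, \xi_2, \xi_3) \coloneqq \bigl(us - g(s),\ \xi_2 + us^2,\ \xi_3 + us^3\bigr).
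\end{equation*}
For all sufficiently large $n$, if $u \in [u_n, 2u_n]$ and $\Phi_u$ is injective on a Borel set $B \subseteq Q$, then $|Q \setminus B| \geq 1/16$.
\end{lemma}

\begin{proof}
Let $K$ be the Smith--Volterra--Cantor set. Starting from $[0, 1]$, at step $n \geq 1$ we remove a centered open gap of length $4^{-n}$ from each remaining interval. This leaves $2^n$ closed intervals of length $\ell_n = 2^{-n-1}(1 + 2^{-n})$, which we call the intervals of generation $n$. We have $|K| = 1/2$.

Fix $\psi \in C^\infty(\R)$ that is positive on $(0, 1)$, vanishes elsewhere, and has integral one. Put $\varepsilon_n \coloneqq 2^{-n^2}$, and define $g$ by $g(0) = 0$ and
\begin{equation*}
	g'(s) \coloneqq \sum_{n \geq 1} \sum_{c} \varepsilon_n 4^n \psi\bigl(4^n(s - c)\bigr),
\end{equation*}
where $c$ runs over the left endpoints of the gaps removed at step $n$. The series converges uniformly with all its derivatives. The gaps are dense in $[0, 1]$, so $g$ is strictly increasing there, while $g' = 0$ on $K$. The function $g$ increases by $\varepsilon_n$ across a gap of step $n$. Across an interval of generation $n$ it increases by
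\begin{equation*}
	r_n \coloneqq \sum_{j \geq 1} 2^{j-1} \varepsilon_{n+j}, \qquad\text{where}\qquad
	\frac{r_n}{\varepsilon_n} \leq \sum_{j \geq 1} 4^{-nj} \to 0.
\end{equation*}

Set $u_n \coloneqq \varepsilon_n / \ell_n$, which tends to $0$. Let $u \in [u_n, 2u_n]$, that is, $u\ell_n/2 \leq \varepsilon_n \leq u\ell_n$, and write $\phi(s) \coloneqq us - g(s)$. Consider an interval of generation $n - 1$ with left endpoint $c$. On its left and right subintervals of generation $n$, the function $\phi - \phi(c)$ takes values in
\begin{equation*}
	[-r_n,\ u\ell_n] \qquad\text{and}\qquad
	\bigl[u\ell_n - \varepsilon_n - 2r_n,\ u(2\ell_n + 4^{-n}) - \varepsilon_n\bigr],
\end{equation*}
respectively. Both are contained in $[-2r_n,\ u(\tfrac{3}{2}\ell_n + 4^{-n})]$. Summing over the $2^{n-1}$ intervals and using $2^n/u \leq 1/\varepsilon_n$, we get
\begin{equation}\label{image}
	\frac{|\phi(K)|}{u} \leq \frac{3}{4} \, 2^n \ell_n + 2^{-n-1} + \frac{r_n}{\varepsilon_n} \longrightarrow \frac{3}{8}.
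\end{equation}
Let $E \coloneqq B \cap (K \times [0, 1]^2)$. On $E$, the map $\Phi_u$ is injective and has Jacobian $u - g'(s) = u$. The area formula gives
\begin{equation*}
	u|E| = |\Phi_u(E)| \leq |\phi(K)| (1 + u)^2.
\end{equation*}
By \eqref{image}, $|E| \leq 7/16$ for large $n$. Therefore $|Q \setminus B| \geq 1/2 - 7/16 = 1/16$.
\end{proof}

\section{Main Results}\label{sec3}
Our first theorem is the converse of Proposition~\ref{prop_proj}. The classical superposition principle for the continuity equation (\cite{AGS}, Theorem 8.2.1) represents a solution by random integral curves. We need a representation that also records the entropy inequalities.

\begin{theorem}[Superposition Principle]\label{thm_sp}
Let $(f_t)$ be a measure-valued entropy solution on $[0, T)$. Then there is a dissipative flow $(X, V)$ such that $(X_t, V_t)$ has law $f_t$ for $t = 0$ and for a.e.\ $t \in (0, T)$.
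\end{theorem}

The second theorem is the counterexample.

\begin{theorem}[Non-existence]\label{thm_ne}
Let $d \geq 6$. There exist $v_0 \in C_c^\infty(\R^d; \R^d)$ and $\rho_0 \in \mathcal{P}(\R^d)$, with a smooth compactly supported density on a smooth three-dimensional submanifold, such that $x \mapsto x + tv_0(x)$ is injective on $\supp \rho_0$ for all $t \in [0, 1]$ and the following holds. For every $T > 1$ and every measure-valued entropy solution $(f_t)$ on $[0, T)$ with initial datum $(\rho_0, v_0)$:
\begin{enumerate}[label=(\roman*), nosep]
\item $f_t$ agrees with the free flow for a.e.\ $t \in [0, 1]$,
\item there are nondegenerate intervals $I_n \subset (1, T)$, converging to the point $1$, such that $f_t$ fails to be monokinetic for a.e.\ $t \in I_n$.
\end{enumerate}
In particular, for no $T > 1$ does $(\rho_0, v_0)$ have an entropy solution on $[0, T)$.
\end{theorem}

Two comments may help in reading the proofs.

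\begin{remark}
If $v_0$ has Lipschitz constant $L$, the free flow is monokinetic for $t < 1/L$. So for a smooth velocity, existence can only fail after a positive time. For continuous velocities it can fail at once; see Section~\ref{Ex3}.
\end{remark}

\begin{remark}
Here is the picture behind Theorem~\ref{thm_ne}. Suppose that two particles with parameters $s_1 \neq s_2$ collide on $\mathcal{M}$. They leave $\mathcal{M}$, and $(D_1, D_2, D_3)$ becomes proportional to $(1, s_1 + s_2, s_1 s_2)$. Lemma~\ref{lem_rigid} shows that no later interaction can change this direction. The position of a particle thus keeps a record of the size $(s_1 - s_2)^2$ of its first collision, which rules out a cascade of ever smaller collisions accumulating at time $1$. Almost every particle must then move freely for a while after time $1$, and by Lemma~\ref{lem_overlap} the free particles overlap.
\end{remark}

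We use Strassen's theorem \cite{Str} in the following form. If $\mu, \nu \in \mathcal{P}(\R^n)$ have compact support and $\nu(F) \leq \mu(F)$ for all convex $F$, then there are random vectors $M \sim \mu$ and $N \sim \nu$ with $\E[M \,|\, N] = N$. Its extension to infinitely many times, which we repeat below, goes back to Doob \cite{Doo}.

\begin{proof}[Proof of Theorem~\ref{thm_sp}]
We first show that the $f_t$ have a common compact support. Take $R > 0$ such that $|x|, |v| \leq R$ on $\supp f_0$. Let $\theta \in C_c^1([0, T))$ be nonincreasing, and let $\zeta \in C_c^1(\R^d)$ be nonnegative and equal to $1$ near $0$. Use $S = (|v| - R)^+$ and $\varphi = \theta(t) \zeta(x/n)$ in \eqref{ent_weak}, and let $n \to \infty$. This gives $\int \theta'(t) f_t(S) \,dt \geq 0$, so $|v| \leq R$ holds $f_t$-a.s.\ for a.e.\ $t$. Next use $S = 1$ and multiply $\varphi$ by $\psi(|x| - R - Rt)$, where $\psi \in C^1(\R)$ is bounded, nondecreasing, and zero exactly on $(-\infty, 0]$. The operator $\partial_t + v \cdot \nabla$ sends this factor to a nonpositive function when $|v| \leq R$. The same argument thus gives $|x| \leq R(1 + t)$, $f_t$-a.s.\ for a.e.\ $t$. In particular, \eqref{ent_weak} holds for all convex $S$.

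Now let $H \in C^1(\R \times \R^{2d})$ be convex in $v$, and let $\theta \in C_c^1((-\infty, T))$ be nonnegative. Let $\eta$ be a nonnegative mollifier on $\R \times \R^d$ with small support. Apply \eqref{ent_weak} with $\varphi(t, x) = \eta(t - r, x - y)$ and $S = \theta(r) H(r, y, \cdot)$, integrate over $(r, y)$, and let $\eta$ tend to the Dirac mass. We obtain
\begin{equation*}
	\int_0^T f_t\bigl((\partial_t + v \cdot \nabla_x)(\theta H)\bigr) \,dt + \theta(0) f_0(H(0, \cdot)) \geq 0.
\end{equation*}
Let $\mathcal{T}$ consist of $0$ and all $t \in (0, T)$ for which $\frac{1}{2\varepsilon} \int_{t-\varepsilon}^{t+\varepsilon} f_r \,dr \to f_t$ weakly as $\varepsilon \to 0$. This set has full measure. Letting $\theta$ approximate indicator functions, we get
\begin{equation}\label{ent_H}
	f_t(H(t, \cdot)) - f_r(H(r, \cdot)) \leq \int_r^t f_\tau\bigl((\partial_t H + v \cdot \nabla_x H)(\tau, \cdot)\bigr) \,d\tau,
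	\qquad r < t \text{ in } \mathcal{T}.
\end{equation}

Let $\mu_t$ be the law of $(x - tv, v)$ under $f_t$. For smooth convex $F$, the choice $H = F(x - tv, v)$ makes the right-hand side of \eqref{ent_H} vanish. By approximation, $t \mapsto \mu_t(F)$ is nonincreasing on $\mathcal{T}$ for every convex $F$. Differences of convex functions are dense in the continuous functions on a compact set, so $t \mapsto \mu_t$ is weakly continuous on $\mathcal{T}$ except at countably many points.

Take finite sets $\mathcal{D}_n \ni 0$ increasing to a dense subset $\mathcal{D}$ of $\mathcal{T}$. Composing the kernels from Strassen's theorem backward in time gives a reverse martingale on $\mathcal{D}_n$ with marginals $\mu_r$. By compactness and a diagonal argument, we obtain a bounded reverse martingale $(M_r)_{r \in \mathcal{D}}$ with these marginals. For $t \in [0, T)$, let $\G_t$ be generated by the null sets and the $M_r$ with $r \in \mathcal{D}$, $r \geq t$. For large $n$, let $r_n(t)$ be the smallest point of $\mathcal{D}_n \cap [t, T)$, and define $M_t \coloneqq \limsup_n M_{r_n(t)}$ componentwise. This is a measurable extension of $M$. By martingale convergence, $M_t = \E[M_0 \,|\, \G_t]$ for every $t$, and $M_t$ has law $\mu_t$ for a.e.\ $t$.

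Write $M_t = (Y_t, V_t)$ and $\widetilde{X}_t \coloneqq Y_t + tV_t$. Then $(\widetilde{X}_t, V_t)$ is $\G_t$-measurable, and it has law $f_t$ for $t \in \mathcal{D}$ and for a.e.\ $t$. It remains to show that $\widetilde{X}$ is a modification of $X_t \coloneqq Y_0 + \int_0^t V_r \,dr$. Put
\begin{equation*}
	I(t) \coloneqq f_t(|x|^2), \qquad J(t) \coloneqq f_t(x \cdot v), \qquad e(t) \coloneqq f_t(|v|^2).
\end{equation*}
Applying \eqref{ent_H} to $\pm|x|^2$, $\pm x \cdot v$ and $|v|^2$ shows that, on $\mathcal{T}$, $I$ is a primitive of $2J$, $J$ is a primitive of $e$, and $e$ is nonincreasing. Let $r < t$ be in $\mathcal{D}$. Since $\widetilde{X}_t - (t - r)V_t = Y_t + rV_t = \E[\widetilde{X}_r \,|\, \G_t]$, we have
\begin{equation*}
\begin{split}
	\E\bigl|\widetilde{X}_t - \widetilde{X}_r - (t - r)V_t\bigr|^2
	&= I(r) - \bigl(I(t) - 2(t - r)J(t) + (t - r)^2 e(t)\bigr)\\
	&= \int_r^t 2(\tau - r)\bigl(e(\tau) - e(t)\bigr) \,d\tau
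	\leq (t - r)^2 \bigl(e(r) - e(t)\bigr).
\end{split}
\end{equation*}
Also $\E|V_\tau - V_t|^2 \leq e(r) - e(t)$ for $\tau \in [r, t]$. Hence
\begin{equation*}
	\biggl\lVert \widetilde{X}_t - \widetilde{X}_r - \int_r^t V_\tau \,d\tau \biggr\rVert_{L^2} \leq 2(t - r) \sqrt{e(r) - e(t)}.
\end{equation*}
Summing over fine partitions with points in $\mathcal{D}$ and using \eqref{mesh}, we get $\widetilde{X}_t = X_t$ a.s.\ for $t \in \mathcal{D}$. Taking limits along $r_n(t)$ extends this to every $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ne}]
It suffices to treat $d = 6$. For larger $d$ we append coordinates in which the initial positions and velocities vanish. These remain zero along every dissipative flow.

\emph{Step 1: the data.} Let $g$, $u_n$, $Q$ and $\Phi_u$ be as in Lemma~\ref{lem_overlap}. Let $\lambda \in \mathcal{P}(\R^3)$ have a smooth density that is positive in the interior of $Q$ and zero elsewhere. To a label $(s, \xi_2, \xi_3)$ we attach the line $Z$ of \eqref{def_Z} with $\xi_1 = -g(s)$. The first three coordinates of $Z(u)$ are then given by $\Phi_u$, and together with $u$ they determine the other three. Let $f_0$ be the law of $(Z(-1), Z')$ under $\lambda$, so that time $t$ corresponds to $u = t - 1$.

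The map $\Phi_{-1}$ is a diffeomorphism of $\R^3$, because $s \mapsto -s - g(s)$ has derivative at most $-1$. So the law $\rho_0$ of $Z(-1)$ has a smooth compactly supported density on the three-dimensional graph $\{w : (-1, w) \in \mathcal{M}\}$. Also, $Z'$ is a smooth function of the first three coordinates of $Z(-1)$. Multiplying this function by a cutoff equal to $1$ on $\supp \rho_0$ gives $v_0$. For $u \leq 0$, the function $s \mapsto us - g(s)$ is strictly decreasing on $[0, 1]$, so $\Phi_u$ is injective on $Q$. This proves the injectivity claim.

Let $(f_t)$ be a measure-valued entropy solution on $[0, T)$ with $T > 1$, and let $(X, V)$ be a dissipative flow given by Theorem~\ref{thm_sp}. The label is a function of $X_0$ and has law $\lambda$. We have $V_0 = Z'$ and $X_0 + tV_0 = Z(t - 1)$. Fix $t$. By Lemma~\ref{lem_cov}, the regular conditional law of $(s, \xi)$ given $\G_t$ almost surely satisfies the hypothesis of Lemma~\ref{lem_rigid}, with mean line
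\begin{equation}\label{meanline}
	m(u) = X_t + (u + 1 - t)V_t.
\end{equation}
The $(1, 1)$ entry of the covariance matrix in Lemma~\ref{lem_cov} gives
\begin{equation}\label{sign}
	\Cov\bigl(Z_1(t - 1), s \,|\, \G_t\bigr) \geq 0.
\end{equation}

\emph{Step 2: the motion up to time $1$.} For $t \leq 1$, $Z_1(t - 1)$ is a strictly decreasing function of $s$. So \eqref{sign} forces $\Var(s \,|\, \G_t) = 0$, and Lemma~\ref{lem_rigid}(ii) gives $V_t = V_0$ a.s. Hence $X_t = Z(t - 1)$ on $[0, 1]$, which proves (i).

In particular, the first coordinate of $X_1$ is $-g(s)$. The first coordinate of $V$ takes values in $[0, 1]$. So for $t > 1$, given $\G_t$, the variable $g(s)$ lies in an interval of length $t - 1$ determined by $X_t$. Let $\omega$ be the modulus of continuity of the inverse of $g|_{[0, 1]}$. Then, given $\G_t$, the variable $s$ lies in an interval of length $\omega(t - 1)$.

\emph{Step 3: no particle leaves $\mathcal{M}$ at time $1$.} For $j = 1, 2, 3$, define
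\begin{equation*}
	N_j(t) \coloneqq D_j(t - 1, X_t), \qquad
	\dot{N}_j(t) \coloneqq (\partial_u D_j + V_t \cdot \nabla_w D_j)(t - 1, X_t).
\end{equation*}
The paths of $N_j$ are Lipschitz, with derivative $\dot{N}_j$ almost everywhere, and they vanish on $[0, 1]$. By \eqref{meanline}, $N_j(t)$ and $\dot{N}_j(t)$ are the value and the derivative of $u \mapsto D_j(u, m(u))$ at $u = t - 1$. Lemma~\ref{lem_rigid}(i) and \eqref{sign} show that for each $t$, almost surely,
\begin{equation}\label{N1}
	N_1(t) = \Var\bigl(Z_1(t - 1) \,|\, \G_t\bigr), \qquad
	\dot{N}_1(t) = 2\Cov\bigl(Z_1(t - 1), s \,|\, \G_t\bigr) \geq 0.
\end{equation}
Since $Z_1(t - 1)$ is a function of $s$, we have $\Var(s \,|\, \G_t) > 0$ on $\{N_1(t) > 0\}$. By Lemma~\ref{lem_rigid}(iii) and Step 2, for each $t > 1$ we have, a.s.\ on this event,
\begin{equation}\label{ratios}
	N_1(t) \dot{N}_j(t) = N_j(t) \dot{N}_1(t) \quad (j = 2, 3), \qquad
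	0 < \kappa(t) \leq 4\omega(t - 1)^2,
\end{equation}
where $\kappa \coloneqq (N_2/N_1)^2 - 4N_3/N_1$.

By Fubini's theorem, almost every path has the following two properties for a.e.\ $t$: $\dot{N}_1(t) \geq 0$, and \eqref{ratios} holds if $N_1(t) > 0$. Fix such a path. Then $N_1$ is nondecreasing. Let
\begin{equation*}
	\tau \coloneqq \sup\{t \in [0, T) : N_1(t) = 0\} \in [1, T].
\end{equation*}
Suppose that $\tau < T$. On $(\tau, T)$, the ratios $N_2/N_1$ and $N_3/N_1$ are locally Lipschitz with zero derivative. So $\kappa$ is constant there. By \eqref{ratios}, this constant is positive and at most $4\omega(t - 1)^2$ for a.e.\ $t \in (\tau, T)$. Since $\omega(0+) = 0$, this excludes $\tau = 1$. We conclude that
\begin{equation}\label{tau}
	\tau > 1 \quad \text{almost surely}.
\end{equation}

\emph{Step 4: the motion is free before $\tau$.} Fix $t$. By \eqref{N1} and Lemma~\ref{lem_cov}, a.s.\ on $\{N_1(t) = 0\}$ the variable $Z_1(t - 1)$ equals its conditional mean, the first coordinate of $X_t$. By continuity, almost every path satisfies this equality for all $t < \tau$. Differentiating, we see that the first coordinate of $V_t$ equals $s$ for a.e.\ $t < \tau$.

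By Fubini's theorem, for a.e.\ $t$ we thus have $\Var(s \,|\, \G_t) = 0$ a.s.\ on the event $\{N_1(t) = 0\}$, which belongs to $\G_t$. Lemma~\ref{lem_rigid}(ii) gives $V_t = V_0$ on this event. Integrating in time, we find that for a.e.\ $t$,
\begin{equation}\label{free}
	(X_t, V_t) = (Z(t - 1), Z') \quad \text{a.s.\ on } \{\tau > t\}.
\end{equation}

\emph{Step 5: conclusion.} Lebesgue measure on $Q$ is absolutely continuous with respect to $\lambda$. So there is $c > 0$ such that $\lambda(A) \geq c$ for all Borel $A \subseteq Q$ with $|A| \geq 1/16$. Let $I_n \coloneqq [1 + u_n, 1 + 2u_n]$. By \eqref{tau}, for all large $n$ we have $I_n \subset (1, T)$, $\PP(\tau \leq 1 + 2u_n) < c$, and the conclusion of Lemma~\ref{lem_overlap}.

For such $n$, let $t \in I_n$ satisfy \eqref{free}, and suppose that $V_t = v(X_t)$ a.s.\ for a Borel map $v$. Let $B$ be the set of labels in $Q$ for which $v(Z(t - 1)) = Z'$. By \eqref{free},
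\begin{equation*}
	\lambda(Q \setminus B) \leq \PP(\tau \leq t) < c.
\end{equation*}
Two labels in $B$ with the same image under $\Phi_{t-1}$ have the same position $Z(t - 1)$. They then have the same velocity, hence the same $s$, and so they coincide. Thus $\Phi_{t-1}$ is injective on $B$. Lemma~\ref{lem_overlap} gives $\lambda(Q \setminus B) \geq c$, a contradiction. This proves (ii).
\end{proof}

The theorem leaves several cases undecided. Lemma~\ref{lem_rigid} uses all six coordinates, and we prove nothing in dimensions $2$ to $5$. The proof also needs room for deflected particles to leave the manifold that carries the mass, so it does not apply to absolutely continuous $\rho_0$. Lastly, Theorem~\ref{thm_sp} uses the full family \eqref{entropy}, and we do not exclude weak solutions that satisfy only the energy inequality.

\section{Examples}\label{sec4}
Because Theorem~\ref{thm_ne} covers all measure-valued entropy solutions, it also constrains the usual ways of constructing solutions. We illustrate this in three settings. Throughout, $d \geq 6$ and $f_0$ is the datum $(\rho_0, v_0)$ of Theorem~\ref{thm_ne}.

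\subsection{Sticky Particle Approximations.}\label{Ex1}
Consider finitely many point masses that start at distinct positions, move freely, and merge with conservation of momentum when they meet. Pick one at random according to its mass. Its position and velocity form a dissipative flow with $\G_t = \sigma(X_t)$, so the system is an entropy solution. In dimension one, global solutions are obtained as limits of such systems \cite{BG}.

Let $T > 1$, and let $(\rho^n, v^n)$ be any entropy solutions on $[0, T)$, for instance sticky particle systems. Assume that their initial laws are supported in a fixed ball and converge weakly to $f_0$. We claim that no subsequence of $(\rho^n, \rho^n v^n)$ converges in distributions to a solution of \eqref{euler} on $(0, T) \times \R^d$, admissible or not.

Indeed, the corresponding measures $f^n_t \,dt$ have a common compact support, by the proof of Theorem~\ref{thm_sp}. Along a further subsequence they converge to a measure $f_t \,dt$, and \eqref{ent_weak} passes to the limit. By Theorem~\ref{thm_sp} and Proposition~\ref{prop_proj}, the limiting density and momentum $(\rho, \rho b)$ satisfy \eqref{reynolds}. If they also satisfied \eqref{euler}, we would have $\dv(\rho a) = 0$. Testing with a vector field equal to $\theta(t) x$ near the support of $\rho$ gives
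\begin{equation*}
	\int_0^T \theta(t) \int \operatorname{tr} a(t, x) \,\rho_t(dx) \,dt = 0, \qquad \theta \in C_c^\infty((0, T)).
\end{equation*}
So $a = 0$, and $f_t$ is monokinetic for a.e.\ $t$. This contradicts Theorem~\ref{thm_ne}. Thus a nonzero stress $\rho a$ survives in the limit, however the particles are placed.

\subsection{A McKean--Vlasov Equation.}\label{Ex2}
Dermoune \cite{Der99} described one-dimensional sticky dynamics by the equation
\begin{equation}\label{mkv}
	X_t = X_0 + \int_0^t \E[v_0(X_0) \,|\, X_r] \,dr, \qquad X_0 \sim \rho_0.
\end{equation}
As in the calibration problems of \cite{LL}, the coefficient is a conditional expectation given the current state.

Suppose that a Markov process $X$ solves \eqref{mkv} on $[0, T)$, and let $\G_t$ be generated by $(X_r)_{r \geq t}$ and the null sets. The past and the future are conditionally independent given $X_t$, so
\begin{equation*}
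	V_t \coloneqq \E[v_0(X_0) \,|\, X_t] = \E[v_0(X_0) \,|\, \G_t].
\end{equation*}
Hence $(X, V)$ is a dissipative flow with monokinetic marginals. By Proposition~\ref{prop_proj} and Theorem~\ref{thm_ne}, we must have $T \leq 1$. This applies in particular to sticky solutions, for which $X_t$ is a function of $X_r$ whenever $r < t$. The existence of global Markov solutions of \eqref{mkv} for bounded continuous $v_0$, stated for every dimension in \cite{Der05}, therefore fails for $d \geq 6$.

\subsection{Data Without Local Solutions.}\label{Ex3}
Let $f_1$ be the free flow of $f_0$ at time $1$, and let $\rho_1$ be its position marginal. The map $x \mapsto x + v_0(x)$ is continuous and injective on the compact set $\supp \rho_0$. So $f_1$ is monokinetic, with a continuous velocity. It has no entropy solution on any interval $[0, T)$ with $T > 0$, since appending one to the free flow on $[0, 1]$ would contradict Theorem~\ref{thm_ne}.

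Data with this property are weakly dense in $\mathcal{P}(\R^{2d})$. To see this, consider the laws $(1 - \varepsilon)\nu + \varepsilon f_1$, where $0 < \varepsilon < 1$ and $\nu$ consists of finitely many point masses at distinct positions outside $\supp \rho_1$. These laws are monokinetic, and they are dense because $\supp \rho_1$ is nowhere dense. Suppose that one of them has an entropy solution, and represent it by a dissipative flow. Since the speeds are bounded, the event $\{X_0 \in \supp \rho_1\}$ is determined by $X_t$ for all small $t$, so it belongs to $\G_t$. Conditioning on it gives a dissipative flow on a short time interval, with initial law $f_1$ and monokinetic marginals for a.e.\ $t$. By Proposition~\ref{prop_proj}, this is impossible.

Thus, for $d \geq 6$, the comeager set of collision-free data found in \cite{BD} coexists with a dense set of data that have no entropy solution, even locally in time.

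\end{document}
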